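\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bk}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Non-tempered Borel Anosov subgroups in type $A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim, Minsky, and Oh conjectured that $L^2(\Gamma\bk G)$ is tempered for every Borel Anosov subgroup $\Gamma$ of a higher rank semisimple group $G$. This is known unless $\mathfrak g$ is $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_3(\C)$, $\mathfrak{sl}_3(\mathbb H)$, or $\mathfrak e_6^{-26}$. We show that the conjecture is false in each of these four cases. In $\SL_3(\R)$ and $\SL_3(\C)$ there are Zariski dense counterexamples with limit cone arbitrarily close to the central ray of the Weyl chamber. In $\SL_3(\R)$ there are also Zariski dense counterexamples isomorphic to any closed orientable hyperbolic surface group.
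\end{abstract}

\subjclass[2020]{22E40, 22E46, 58C40}
\maketitle

\section{Introduction}

Let $G$ be a connected non-compact semisimple Lie group with finite center and no compact factors. Fix a Cartan decomposition $G=K\exp(\mathfrak a_+)K$ with Cartan projection $\mu_+\colon G\to\mathfrak a_+$. We write $\mathfrak a_{++}$ for the interior of $\mathfrak a_+$, $W$ for the Weyl group, and $\rho$ for the half sum of the positive restricted roots with multiplicities. To a discrete subgroup $\Gamma$ we attach its limit cone $\mathcal L_\Gamma$, which is the asymptotic cone of $\mu_+(\Gamma)$, the joint spectrum $\widetilde\sigma\subseteq\mathfrak a_\C^\ast$ of the invariant differential operators on $L^2(\Gamma\bk G/K)$, and the critical exponent
\[
\delta_\rho(\Gamma)\coloneqq\inf\Big\{s\in\R\colon\sum_{\gamma\in\Gamma}e^{-s\rho(\mu_+(\gamma))}<\infty\Big\}.
\]
Lutsko, Weich, and Wolf showed that this exponent governs the spectrum.

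\begin{known}[{\cite[Thm.~1.1, Cor.~1.3, Prop.~1.6]{LWW}}]\label{thmA}
For every discrete subgroup $\Gamma$,
\[
L^2(\Gamma\bk G)\text{ is tempered}\iff\widetilde\sigma\subseteq i\mathfrak a^\ast\iff\delta_\rho(\Gamma)\le1 .
\]
The least $\theta\ge0$ with $\Re\widetilde\sigma\subseteq\theta\operatorname{conv}(W\rho)$ is $\theta=\max(0,\delta_\rho(\Gamma)-1)$. If the restricted root system is $A_2$, then $\theta\rho\in\widetilde\sigma$.
\end{known}

A finitely generated subgroup $\Gamma$ is \emph{Borel Anosov} if there are $c,C>0$ with $\alpha(\mu_+(\gamma))\ge c|\gamma|-C$ for all simple roots $\alpha$ and all $\gamma\in\Gamma$, where $|\gamma|$ is the word length. Such a group is discrete and satisfies $\mathcal L_\Gamma\subseteq\mathfrak a_{++}\cup\{0\}$. Kim, Minsky, and Oh \cite[Conj.~1.14]{KMO24} conjectured that $\delta_\rho(\Gamma)\le1$ for every Borel Anosov subgroup when $G$ has real rank at least $2$. They verified this for Hitchin groups and for self-joinings of convex cocompact groups. The following theorem proves the conjecture apart from four Lie algebras.

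\begin{known}[{\cite[Thm.~1.4]{LWW}, \cite[Thm.~B]{Wol26}}]\label{thmB}
Suppose that $G$ has real rank at least $2$ and that $\mathfrak g$ is none of $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_3(\C)$, $\mathfrak{sl}_3(\mathbb H)$, $\mathfrak e_6^{-26}$. If $\Gamma$ is discrete and $\mathcal L_\Gamma\subseteq\mathfrak a_{++}\cup\{0\}$, then $L^2(\Gamma\bk G)$ is tempered.
\end{known}

Wolf weakened the hypothesis on the limit cone in \cite{Wol25} and gave an analytic proof in \cite{Wol26}. These arguments compare different functionals fixed by the opposition involution. The four excluded algebras are those with restricted root system $A_2$, where every such functional is a multiple of $\rho$, and for them the conjecture is left open in \cite{LWW,Wol25,Wol26}. Zariski dense non-tempered subgroups of infinite covolume in a higher rank simple group were first found by Fr\k aczyk and Oh \cite{FO25}. Their examples lie in $\mathrm{SO}(n,2)$ and are not Borel Anosov.

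We prove that all four exceptions are necessary. This decides the conjecture for every $G$ and turns Theorem~\ref{thmB} into an equivalence.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item $L^2(\Gamma\bk G)$ is tempered for every discrete $\Gamma$ with $\mathcal L_\Gamma\subseteq\mathfrak a_{++}\cup\{0\}$.
\item $L^2(\Gamma\bk G)$ is tempered for every Borel Anosov subgroup $\Gamma$.
\item $G$ has real rank at least $2$ and $\mathfrak g$ is none of $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_3(\C)$, $\mathfrak{sl}_3(\mathbb H)$, $\mathfrak e_6^{-26}$.
\end{enumerate}
\end{theorem}

In type $A_2$ we identify $\mathfrak a$ with the traceless real diagonal $3\times3$ matrices and put $v_0\coloneqq\diag(1,0,-1)$. The roots have multiplicity $d=1,2,4,8$ in the four cases, so that
\begin{equation}\label{eq:rho}
\rho(v)=d\,(v_1-v_3).
\end{equation}
For $d=4,8$ the counterexamples are lattices in $\mathrm{Sp}(2,1)$ and $F_4^{-20}$, with $\delta_\rho=5/4$ and $11/8$ (Proposition~\ref{prop:unitary}). For $d=1,2$ the analogous lattices are tempered, and most of the article concerns these two cases. There, neither Zariski density nor a thin limit cone restores temperedness.

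\begin{theorem}\label{thm:dense}
Let $\K=\R$ or $\C$, and let $\mathcal C\subseteq\mathfrak a$ be an open cone containing $v_0$. There is a Borel Anosov subgroup $\Gamma$ of $\SL_3(\K)$, Zariski dense in $\SL_3(\K)$ as a real algebraic group, with
\[
\mathcal L_\Gamma\subseteq\mathcal C\cup\{0\}\qquad\text{and}\qquad\delta_\rho(\Gamma)>1 .
\]
\end{theorem}

Let us describe the construction. We take a free product of two copies of a convex cocompact group $\Delta\subseteq\SL_2(\K)$, placed in the upper left and lower right blocks. If the matrix entries of $\Delta$ are large and not too unbalanced, the norm of a reduced word is roughly the product of the middle entries of its letters. For the inverse word the other diagonal entries appear. Hence $\delta_\rho>1$ as soon as
\begin{equation}\label{eq:series}
\sum_{1\ne g\in\Delta}|g_{11}g_{22}|^{-d}
\end{equation}
exceeds an absolute constant. This series is comparable to the Green's function of the hyperbolic manifold of $\Delta$, without its free term, integrated twice along the geodesic from $0$ to $\infty$. We obtain $\Delta$ by surrounding a piece of this geodesic of length $2T$ with mirrors at distance $R$. For $d\le2$ the resulting tube has capacity $O(R/T)$. Making the entries large only requires $R$ to be a fixed multiple of $T$, and then \eqref{eq:series} is at least of order $T^2$.

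For $\K=\R$ these groups are free. A Borel Anosov subgroup of $\SL_3(\R)$ is virtually free or virtually a surface group \cite{CT20}. An independent argument shows that the second type also occurs, among the representations studied by Barbot \cite{Bar10}.

\begin{theorem}\label{thm:surface}
Let $\Lambda\subseteq\SL_2(\R)$ be a torsion-free cocompact lattice. There is a smooth path of representations $\pi_\eps\colon\Lambda\to\SL_3(\R)$ with $\pi_0(\lambda)=\diag(\lambda,1)$ such that, for all small $\eps\neq0$, the representation $\pi_\eps$ is faithful, its image is Borel Anosov and Zariski dense, and $\delta_\rho(\pi_\eps(\Lambda))>1$.
\end{theorem}

Li, Pan, and Xu \cite{LPX} proved that irreducible representations near $\pi_0$ have limit sets in $\mathbb P(\R^3)$ of Hausdorff dimension close to $3/2$. It follows from Theorem~\ref{thm:surface} that the dimension can exceed $3/2$ (Corollary~\ref{cor:dim}).

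\begin{remark}
Two questions are not answered here.
\begin{enumerate}
\item Our examples for $\mathfrak{sl}_3(\mathbb H)$ and $\mathfrak e_6^{-26}$ are not Zariski dense. Neither the conjecture nor Theorem~\ref{thmB} assumes density, but we do not know whether dense counterexamples exist in these two groups. The construction above does not apply, since the integral in \eqref{eq:energy} grows exponentially in $R$ when $d>2$.
\item We do not determine the supremum of $\delta_\rho$ over Borel Anosov subgroups. For $\SL_3(\R)$ it lies in $(1,3/2]$, where the upper bound comes from Property~(T); see \cite[\S1.1]{LWW}.
\end{enumerate}
\end{remark}

\section{Convex cocompact groups with a large orthogonal series}\label{sec:rankone}

\subsection{Notation and statement}
In this section and the next, $\K=\R$ or $\C$ and $d=\dim_\R\K$. The group $\SL_2(\K)$ acts on the upper half-space $X=\K\times\R_{>0}$, the hyperbolic space of dimension $d+1$. Let $\ell(s)=(0,e^s)$ be the geodesic from $0$ to $\infty$ and let $o=\ell(0)$. For $x\in X$ we put
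\[
r(x)=\dist(x,\ell),\qquad t(x)=\log|x|,
\]
where $|x|$ is the Euclidean norm. The point of $\ell$ nearest to $x$ is $\ell(t(x))$. With an angular variable $\vartheta\in S^{d-1}$ we have
\begin{equation}\label{eq:coords}
|\nabla t|=\frac1{\cosh r},\qquad \mathrm{dvol}=\cosh r\,\sinh^{d-1}r\;\mathrm dr\,\mathrm dt\,\mathrm d\vartheta .
\end{equation}
For $g\in\SL_2(\K)$ let $N(g)\coloneqq|g_{11}g_{22}|^{1/2}$. The goal of this section is the following.

\begin{proposition}\label{prop:block}
Let $k\ge1$ and $Q>0$. There are $A\ge12$ and a torsion-free convex cocompact subgroup $\Delta\subseteq\SL_2(\K)$, Zariski dense over $\R$, such that
\begin{enumerate}
\item $N(g)\ge A^k$ for all $1\ne g\in\Delta$,
\item $A^{-1}N(g)\le|g_{ij}|\le A\,N(g)$ for all $1\neq g\in\Delta$ and all $i,j$,
\item $\sum_{1\ne g\in\Delta}N(g)^{-2d}>Q$.
\end{enumerate}
\end{proposition}

We fix $k$ and work with a large parameter $T\ge2$. We set
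\[
A\coloneqq e^{T+1},\qquad R\coloneqq k(T+1)+1 .
\]
Until the end of this section, positive constants $c,C$ may depend on $k$ but not on $T$.

\subsection{A tube of mirrors}
We enclose a convex set by walls of a right-angled tiling. This device goes back to Scott \cite{Sco78} and Agol, Long, and Reid \cite{ALR01}.

Let $\mathcal R$ be the group generated by the reflections in the sides of a regular right-angled pentagon if $d=1$, or of a regular compact right-angled dodecahedron if $d=2$. The fixed hyperplanes of the reflections in $\mathcal R$ are called \emph{mirrors}. They cut $X$ into congruent compact tiles, and distinct mirrors that meet are orthogonal. Let $D$ be the diameter of a tile, and let $n_0$ be the maximal number of mirrors meeting a closed unit ball. Put $C_0\coloneqq(2n_0+2)D$.

\begin{lemma}\label{la:mirror}
Let $[y,x]$ be a geodesic segment of length $C_0$. There is a mirror that strictly separates $x$ from $y$ and is disjoint from the hyperplane through $y$ orthogonal to $[y,x]$.
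\end{lemma}

\begin{proof}
Choose tiles containing $y$ and $x$. The number of mirrors separating them is the length of a shortest gallery between them, so it is at least $C_0/D-1>2n_0$. One of these mirrors, say $H$, therefore has distance more than $1$ from both $x$ and $y$. Seen from $y$, it lies in a cone of half-angle $\arcsin(1/\cosh\dist(y,H))<\pi/4$. This cone contains the direction of $x$. Hence every point of $H$ is seen at an angle less than $\pi/2$ from that direction.
\end{proof}

Let $Z=\{r\le R\}$, a closed convex set. Let $\mathcal M$ be the finite set of mirrors that are disjoint from $Z$ and meet the compact set $\{r\le R+C_0,\ |t|\le T\}$. For $H\in\mathcal M$, let $H^-$ be the open half-space bounded by $H$ that misses $Z$. Define
\[
P\coloneqq X\setminus\bigcup_{H\in\mathcal M}H^- .
\]
This is a finite-sided convex polyhedron with $Z$ in its interior.

\begin{lemma}\label{la:P}
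We have $P\cap\{|t|\le T\}\subseteq\{r\le R+C_0\}$ and $X\setminus P\subseteq\{|t|\le T+1\}$.
\end{lemma}

\begin{proof}
Suppose that $|t(x)|\le T$ and $r(x)>R+C_0$. The function $t$ is constant on the perpendicular from $\ell$ to $x$. Apply Lemma~\ref{la:mirror} to the part of this perpendicular on which $R\le r\le R+C_0$. The hyperplane orthogonal to it at $r=R$ supports $Z$, and the resulting mirror $H$ lies on the other side of this hyperplane. Hence $H\in\mathcal M$ and $x\in H^-$.

Now let $H\in\mathcal M$ be arbitrary. Then $H^-$ is a Euclidean half-ball with some center $z_0\in\K$ and radius $|z_0|/\cosh\dist(H,\ell)\le|z_0|/3$. So $t$ varies by at most $\log2$ on its closure, which contains a point with $|t|\le T$.
\end{proof}

All dihedral angles of $P$ are right angles. The reflections in its sides therefore generate a Coxeter group $\mathcal R_P\subseteq\mathcal R$ with strict fundamental domain $P$; see \cite{Vin85}. The word length of $w\in\mathcal R_P$ is the number of walls of the tiling by copies of $P$ that separate $o$ from $wo$. These walls are mirrors, so there are at most $n_0(\dist(o,wo)+1)$ of them. Thus the orbit map of $\mathcal R_P$ is a quasi-isometric embedding, that is, $\mathcal R_P$ is convex cocompact.

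By Selberg's lemma, the preimage of $\mathcal R\cap\mathrm{PSL}_2(\K)$ in $\SL_2(\K)$ has a torsion-free subgroup $\Lambda_0$ of finite index. It does not contain $-1$, so we may also regard it as a subgroup of $\mathcal R$, of finite index $m$. We fix $\Lambda_0$ independently of $T$ and put
\[
\Delta\coloneqq\Lambda_0\cap\mathcal R_P .
\]
This group is torsion-free and convex cocompact, and it has index at most $m$ in $\mathcal R_P$.

\subsection{Matrix entries}
\begin{proof}[Proof of Proposition~\ref{prop:block}\,(i) and (ii)]
Let $1\ne g\in\Delta$. Since $gZ$ lies in the interior of $gP$, it is disjoint from $P$. Hence $\dist(\ell,g\ell)\ge2R$, and $g\ell\subseteq\{|t|\le T+1\}$ by Lemma~\ref{la:P}. The same holds for $g^{-1}$. So the four endpoints
\[
g\cdot0=\frac{g_{12}}{g_{22}},\quad g\cdot\infty=\frac{g_{11}}{g_{21}},\quad g^{-1}\cdot0=-\frac{g_{12}}{g_{11}},\quad g^{-1}\cdot\infty=-\frac{g_{22}}{g_{21}}
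\]
have modulus in $[A^{-1},A]$. In other words, each ratio of an off-diagonal entry to a diagonal entry has modulus in this interval. Taking geometric means of two such ratios or their inverses gives (ii).

Recall that $2\cosh\dist(o,ho)=\sum_{i,j}|h_{ij}|^2$ for $h\in\SL_2(\K)$. We apply this to $h=a_{-s}ga_{s'}$, where $a_s=\diag(e^{s/2},e^{-s/2})$. With $p=\log|g_{11}/g_{22}|$ and $q=\log|g_{12}/g_{21}|$ we get
\begin{equation}\label{eq:cosh}
\cosh\dist(\ell(s),g\ell(s'))=|g_{11}g_{22}|\cosh(s-s'-p)+|g_{12}g_{21}|\cosh(s+s'-q).
\end{equation}
Minimizing over $s$ and $s'$ gives $|g_{11}g_{22}|+|g_{12}g_{21}|\ge\cosh2R$. The two summands differ by at most $\det g=1$. Hence $N(g)\ge\sinh R\ge e^{R-1}=A^k$.
\end{proof}

We also have $|g_{12}g_{21}|\ge N(g)^2/2$. By \eqref{eq:cosh},
\[
e^{\dist(\ell(s),g\ell(s'))}\ge N(g)^2\big(\cosh(s-s'-p)\cosh(s+s'-q)\big)^{1/2},
\]
and therefore
\begin{equation}\label{eq:double}
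\int_\R\int_\R e^{-d\cdot\dist(\ell(s),g\ell(s'))}\,\mathrm ds\,\mathrm ds'\le C\,N(g)^{-2d},\qquad1\ne g\in\Delta .
\end{equation}

\subsection{A lower bound for the Green's function}
Let $M=\Delta\bk X$. Let $\varphi$ be the $\mathcal R_P$-invariant function on $X$ that equals $\max(0,1-|t|/T)$ on $P$. It is Lipschitz, and by Lemma~\ref{la:P} it descends to a compactly supported function on $M$. The same lemma and \eqref{eq:coords} give
\begin{equation}\label{eq:energy}
\int_M|\nabla\varphi|^2\le\frac{2m\operatorname{vol}(S^{d-1})}{T}\int_0^{R+C_0}\frac{\sinh^{d-1}r}{\cosh r}\,\mathrm dr\le\frac{4\pi m(R+C_0)}T\le C .
\end{equation}
This is where we use $d\le2$. For $d=2$, the linear growth of energy on large embedded balls also plays a central role in \cite{BD17}.

The set $U\coloneqq\{r\le1,\ |t|\le T/2\}$ lies in the interior of $P$ and so embeds in $M$. Its volume is a constant multiple of $T$, and $\varphi\ge1/2$ on it. Thus
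\begin{equation}\label{eq:mass}
\int_U\varphi\ge cT\qquad\text{and}\qquad\int_M\varphi^2\ge cT .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:block}\,(iii) and of Zariski density]
Let $\mathcal G(x,y)$ be the Green's function of $X$. In terms of $\varrho=\dist(x,y)$ it equals $\frac1{2\pi}\log\coth(\varrho/2)$ for $d=1$ and $\frac1{4\pi}(\coth\varrho-1)$ for $d=2$. It is locally integrable, and it is at most $Ce^{-d\varrho}$ for $\varrho\ge1$. Put
\[
I(g)\coloneqq\int_U\int_U\mathcal G(x,gy)\,\mathrm dx\,\mathrm dy .
\]
Let $L_M\ge0$ be the Laplacian of $M$ and let $z>0$. By the Cauchy--Schwarz inequality,
\[
\langle\mathbf 1_U,\varphi\rangle^2\le\big\langle(L_M+z)^{-1}\mathbf 1_U,\mathbf 1_U\big\rangle\,\big(\|\nabla\varphi\|_2^2+z\|\varphi\|_2^2\big).
\]
If $p_\tau$ is the heat kernel of $X$, the kernel of $(L_M+z)^{-1}$ is
\[
\sum_{g\in\Delta}\int_0^\infty e^{-z\tau}p_\tau(x,gy)\,\mathrm d\tau\le\sum_{g\in\Delta}\mathcal G(x,gy).
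\]
Letting $z\to0$ and using \eqref{eq:energy} and \eqref{eq:mass}, we obtain $\sum_{g\in\Delta}I(g)\ge cT^2$.

Since $\dist(x,y)\ge|t(x)-t(y)|$, the integral $\int_U\mathcal G(x,y)\,\mathrm dy$ is bounded uniformly in $x\in U$ and $T$. Hence $I(1)\le CT$. For $g\neq1$ and $x,y\in U$ we have
\[
\dist(x,gy)\ge\dist\big(\ell(t(x)),g\ell(t(y))\big)-2\ge1,
\]
so $I(g)\le CN(g)^{-2d}$ by \eqref{eq:double}. Altogether
\[
\sum_{1\ne g\in\Delta}N(g)^{-2d}\ge cT^2-CT,
\]
which exceeds $Q$ for large $T$.

By \eqref{eq:energy} and \eqref{eq:mass}, the bottom of the spectrum of $L_M$ is at most $C/T$. For large $T$ this is less than $d^2/4$. The Elstrodt--Patterson--Sullivan theorem \cite[Thm.~2.21]{Sul87} states that the bottom of the spectrum equals $d^2/4$ whenever the critical exponent of $\Delta$ on $X$ is at most $d/2$. So this exponent exceeds $d/2$. On the other hand, a convex cocompact subgroup of $\SL_2(\K)$ that is not Zariski dense over $\R$ is elementary or, for $\K=\C$, preserves a circle. Its exponent is then at most $d/2$. Hence $\Delta$ is Zariski dense.
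\end{proof}

\section{Free products in $\SL_3(\R)$ and $\SL_3(\C)$}\label{sec:free}

In this section we prove Theorem~\ref{thm:dense}. General combination theorems for Anosov subgroups are known, see e.g.~\cite{DKL19}. We need a precise bound on the loss per letter, so we carry out the ping-pong argument directly.

Let $k\ge7$, and take $A$ and $\Delta$ from Proposition~\ref{prop:block} with $Q=6$. Define two embeddings of $\SL_2(\K)$ into $\SL_3(\K)$ by
\[
j_1(g)=\begin{pmatrix}g_{11}&g_{12}&0\\g_{21}&g_{22}&0\\0&0&1\end{pmatrix},\qquad
j_3(g)=\begin{pmatrix}1&0&0\\0&g_{22}&g_{21}\\0&g_{12}&g_{11}\end{pmatrix}.
\]
They are conjugate under the exchange of the first and third coordinates. Let $\Gamma$ be the group generated by $j_1(\Delta)$ and $j_3(\Delta)$. A \emph{reduced word} is a product
\begin{equation}\label{eq:word}
\gamma=j_{i_1}(g_1)\cdots j_{i_n}(g_n),\qquad n\ge1,\quad 1\ne g_l\in\Delta,\quad i_l\ne i_{l+1}.
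\end{equation}

\subsection{Norms of reduced words}
Below, $\|\cdot\|$ is the operator norm.

\begin{lemma}\label{la:norm}
For a reduced word \eqref{eq:word} put $\Pi\coloneqq\prod_l|(g_l)_{22}|$. Then
\[
2^{-n}\,\Pi\le\|\gamma\|\le36A^4\,(3/2)^n\,\Pi .
\]
The same bounds hold for $\|\gamma^{-1}\|$ with $\prod_l|(g_l)_{11}|$ in place of $\Pi$.
\end{lemma}

\begin{proof}
Let
\[
\mathcal D_1=\Big\{x\in\K^3\colon|x_1|\le\frac{|x_2|}{2A^2},\ \ |x_3|\le3A^2|x_2|\Big\},
\]
and define $\mathcal D_3$ by exchanging $x_1$ and $x_3$. Let $1\ne g\in\Delta$, $x\in\mathcal D_1$, and $y=j_1(g)x$. Proposition~\ref{prop:block} gives $|g_{ij}|\le A^2|g_{22}|$ and $|g_{22}|\ge A^{k-1}\ge12A^4$. Since $y_2=g_{22}x_2+g_{21}x_1$, we have
\begin{equation}\label{eq:middle}
\tfrac12|g_{22}x_2|\le|y_2|\le\tfrac32|g_{22}x_2| .
\end{equation}
Moreover,
\[
|y_1|\le\big(\tfrac12+A^2\big)|g_{22}x_2|\le3A^2|y_2|,\qquad
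|y_3|=|x_3|\le\frac{6A^2}{|g_{22}|}|y_2|\le\frac{|y_2|}{2A^2}.
\]
Thus $j_1(g)\mathcal D_1\subseteq\mathcal D_3$. By symmetry $j_3(g)\mathcal D_3\subseteq\mathcal D_1$, again with \eqref{eq:middle}.

The vectors $e_2$, $e_2+e_1/(2A^2)$, and $e_2+e_3/(2A^2)$ lie in $\mathcal D_1\cap\mathcal D_3$. By induction, the image of each under $\gamma$ lies in $\mathcal D_1\cup\mathcal D_3$, and its middle coordinate has modulus between $2^{-n}\Pi$ and $(3/2)^n\Pi$. This gives the lower bound. It also shows that all coordinates of these images have modulus at most $3A^2(3/2)^n\Pi$. Taking differences, all entries of $\gamma$ have modulus at most $12A^4(3/2)^n\Pi$, which gives the upper bound.

Finally, $\gamma^{-1}$ is a reduced word in the letters $g_l^{-1}$, and $(g^{-1})_{22}=g_{11}$.
\end{proof}

In particular $\|\gamma\|>1$ for every reduced word. So $\Gamma$ is the free product of $j_1(\Delta)$ and $j_3(\Delta)$.

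\subsection{Proof of Theorem~\ref{thm:dense}}
From now on constants may depend on $\Delta$.

\emph{The Anosov property and the limit cone.}
For a reduced word put $L\coloneqq\sum_l\log N(g_l)$. Proposition~\ref{prop:block}\,(i) gives $L\ge nk\log A$. By part (ii) and Lemma~\ref{la:norm},
\[
\big|\log\|\gamma^{\pm1}\|-L\big|\le n\log(2A)+\log(36A^4)\le\frac2kL+C .
\]
Since
\[
\mu_+(\gamma)=\diag\big(\log\|\gamma\|,\ \log\|\gamma^{-1}\|-\log\|\gamma\|,\ -\log\|\gamma^{-1}\|\big),
\]
we obtain, for both simple roots $\alpha$,
\begin{equation}\label{eq:cartan}
\alpha(\mu_+(\gamma))\ge\Big(1-\frac6k\Big)L-C,\qquad\|\mu_+(\gamma)-Lv_0\|_\infty\le\frac4kL+C .
\end{equation}
As $\Delta$ is convex cocompact, the word length of $1\neq g\in\Delta$ is at most $C(1+\dist(o,go))$. We have $e^{\dist(o,go)}\le4A^2N(g)^2$ and $N(g)\ge12$, so this length is at most $C\log N(g)$. Summing over the letters gives $|\gamma|\le CL$. Since $k\ge7$, the first inequality in \eqref{eq:cartan} shows that $\Gamma$ is Borel Anosov. The second shows that $\mathcal L_\Gamma\subseteq\mathcal C\cup\{0\}$, provided $k$ was chosen large enough in terms of $\mathcal C$.

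\emph{Zariski density.}
The real Zariski closure of $\Gamma$ contains $j_1(\SL_2(\K))$ and $j_3(\SL_2(\K))$. These two subgroups generate $\SL_3(\K)$.

\emph{The critical exponent.}
By \eqref{eq:rho} and Lemma~\ref{la:norm},
\[
e^{\rho(\mu_+(\gamma))}=\big(\|\gamma\|\,\|\gamma^{-1}\|\big)^d\le(36A^4)^{2d}\prod_{l=1}^n\Big(\frac94N(g_l)^2\Big)^d .
\]
Summing over the reduced words with $i_1=1$ gives, for $s>0$,
\[
\sum_{\gamma\in\Gamma}e^{-s\rho(\mu_+(\gamma))}\ge(36A^4)^{-2sd}\sum_{n\ge1}F(s)^n,\qquad
F(s)\coloneqq\sum_{1\ne g\in\Delta}\Big(\frac94N(g)^2\Big)^{-sd}.
\]
Proposition~\ref{prop:block}\,(iii) gives $F(1)>6\cdot(4/9)^2>1$. Some finite partial sum of $F(1)$ therefore exceeds $1$, and by continuity $F(s)>1$ for some $s>1$. The Poincar\'e series diverges at this $s$. Hence $\delta_\rho(\Gamma)>1$. \qed

\section{The quaternionic and octonionic cases}\label{sec:unitary}

\subsection{Lattices in unitary groups}
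Let $\K=\mathbb H$ or $\mathbb O$, so that $d=4$ or $8$. Let $G$ be the identity component of the group of linear maps that preserve the determinant on the Jordan algebra of Hermitian $3\times3$ matrices over $\K$. Its Lie algebra is $\mathfrak{sl}_3(\mathbb H)$ or $\mathfrak e_6^{-26}$. A Cartan involution is $g\mapsto(g^\ast)^{-1}$, where the adjoint is taken with respect to the trace form. An element $v\in\mathfrak a$ acts by $x\mapsto vx+xv$.

Let $H$ be the identity component of the stabilizer of
\[
x_0=\begin{pmatrix}0&0&1\\0&1&0\\1&0&0\end{pmatrix}.
\]
This matrix has signature $(2,1)$, and $H$ is the symmetric subgroup locally isomorphic to $\mathrm{Sp}(2,1)$, respectively $F_4^{-20}$; see \cite{Ber57}. Since $(gx)^{-1}=(g^\ast)^{-1}x^{-1}$ and $x_0^{-1}=x_0$, the Cartan involution preserves $H$.

That $L^2(G/H)$ is not tempered is an instance of the criterion of Benoist and Kobayashi \cite{BK15}. The only additional observation we need is that the Cartan projection of $H$ is a regular ray.

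\begin{proposition}\label{prop:unitary}
Every cocompact lattice $\Gamma$ of $H$ is a Borel Anosov subgroup of $G$, and
\[
\delta_\rho(\Gamma)=\frac{3d-2}{2d}=\begin{cases}5/4&\text{if }\K=\mathbb H,\\11/8&\text{if }\K=\mathbb O.\end{cases}
\]
\end{proposition}

\begin{proof}
We have $v_0x_0+x_0v_0=0$, so $v_0\in\mathfrak h$. As $H$ has real rank one,
\[
H=(K\cap H)\exp(\R_{\ge0}v_0)(K\cap H).
\]
Hence $\mu_+(h)=\tau(h)v_0$ for $h\in H$, where $\tau(h)$ is a constant multiple of the displacement of the base point of $H/(K\cap H)$. Both simple roots take the value $1$ on $v_0$. By the \v Svarc--Milnor lemma, $\Gamma$ is Borel Anosov.

The positive restricted roots of $\mathfrak h$ are $\beta$ and $2\beta$, with multiplicities $d$ and $d-1$. The positive eigenvalues of $\operatorname{ad}v_0$ on $\mathfrak g$ are $1$ and $2$, so $\beta(v_0)=1$. The Haar measure of $\{\tau\le T\}$ is therefore comparable to $e^{(3d-2)T}$ for $T\geq 1$. By cocompactness, so is the number of elements of $\Gamma$ in this set. Since $\rho(v_0)=2d$, the formula follows.
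\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The implication (iii)$\Rightarrow$(i) is Theorem~\ref{thmB}, and (i)$\Rightarrow$(ii) is immediate. Suppose that (iii) fails. By Theorem~\ref{thmA} it suffices to find a Borel Anosov subgroup with $\delta_\rho>1$.

Every semisimple group has cocompact lattices \cite{Bor63}. In real rank one they are Borel Anosov and have $\delta_\rho=2$. In the remaining four cases, Theorem~\ref{thm:dense} and Proposition~\ref{prop:unitary} give an example in a group locally isomorphic to $G$. Take its image in the adjoint group and then the preimage in $G$. Both maps have finite kernel and are compatible with $\mu_+$. They therefore preserve the Borel Anosov property and $\delta_\rho$. \qed

\section{Surface groups in $\SL_3(\R)$}\label{sec:surface}

In this section we prove Theorem~\ref{thm:surface}. We deform the flat connection of $\pi_0$ in a direction that is skew-symmetric to first order. Flatness then forces a second order term which shortens geodesics on average. The choice of direction is suggested by Hitchin's Morse theory for the energy on moduli spaces of Higgs bundles \cite{Hit92}, and the treatment of the quadratic obstruction follows the deformation theory of \cite{GM88}. We do not use results from either paper.

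\subsection{A path of flat connections}
Let $X$ be the upper half-plane and $S=\Lambda\bk X$, a closed surface of genus $\mathsf g\ge2$. Let $V=\Lambda\bk(X\times\R^2)$, with its flat connection $\nabla$. At the point $g\cdot i$, where $g\in\SL_2(\R)$, we declare the frame $ge_1,ge_2$ of $V$ to be orthonormal, and we use the tangent frame $\xi_1=g_\ast\partial_y$, $\xi_2=g_\ast\partial_x$.

Then $\nabla$ is the sum of a metric connection and a $1$-form $\Psi$ with values in symmetric endomorphisms. In these frames, $\Psi$ and the rotation $J$ of $V$ are
\[
\Psi(\xi_1)=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\Psi(\xi_2)=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The metric connection preserves $J$. Hence $\nabla J=[\Psi,J]$, that is,
\begin{equation}\label{eq:dJ}
\nabla_{\xi_1}J=2\Psi(\xi_2),\qquad\nabla_{\xi_2}J=-2\Psi(\xi_1).
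\end{equation}

Holomorphic modular forms of weight $3$ for $\Lambda$ are the sections of a line bundle of degree $3(\mathsf g-1)$. By Riemann--Roch there is a non-zero one, $f$. Then
\[
\omega=f(z)\begin{pmatrix}z\\1\end{pmatrix}\mathrm dz
\]
is a closed $1$-form with values in $V\otimes\C$. It satisfies $J\omega=-i\omega$ and $\omega(\xi_1)=i\omega(\xi_2)$. Put $u=\Re\omega$ and $w=u(\xi_2)$. Then $u(\xi_1)=-Jw$, and $|w|$ is a function on $S$ that is not identically zero. The forms $u$ and $Ju=\Im\omega$ are closed. So is the transpose $u^{\mathsf T}=\det(Ju,\cdot)$, because $\det$ is parallel.

Let $E=V\oplus\R$ be the flat bundle of $\pi_0$, with the orthogonal sum metric. We have two closed $\mathfrak{sl}(E)$-valued $1$-forms
\[
\eta=\begin{pmatrix}0&u\\-u^{\mathsf T}&0\end{pmatrix},\qquad\eta'=\begin{pmatrix}0&Ju\\0&0\end{pmatrix}.
\]
The form $\eta$ is skew-symmetric. Multiplying out, we find
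\begin{equation}\label{eq:wedge}
(\eta\wedge\eta)(\xi_1,\xi_2)=\begin{pmatrix}|w|^2J&0\\0&0\end{pmatrix},\qquad
(\eta\wedge\eta'+\eta'\wedge\eta)(\xi_1,\xi_2)_{33}=2|w|^2 .
\end{equation}

\begin{lemma}\label{la:path}
There are a $1$-form $b_0$ with $\mathrm d^\nabla b_0=-\eta\wedge\eta$, a number $\tau_1$, and a smooth path of flat volume-preserving connections $\nabla^\eps$ on $E$ such that, uniformly on $S$,
\[
\nabla^\eps=\nabla+\eps\eta+\eps^2(b_0+\tau_1\eta')+O(\eps^3).
\]
\end{lemma}

\begin{proof}
The parallel sections of $\mathfrak{sl}(E)$ are the multiples of $\diag(1,1,-2)$. By Poincar\'e duality, an $\mathfrak{sl}(E)$-valued $2$-form is exact if and only if its $(3,3)$ entry has integral zero. So $b_0$ exists by \eqref{eq:wedge}.

For $\tau\in\R$ and an $\mathfrak{sl}(E)$-valued $1$-form $b$, the curvature of the connection $\nabla+\eps(\eta+\tau\eta')+\eps^2b$ is $\eps^2\Phi(\eps,\tau,b)$, where
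\[
\Phi(\eps,\tau,b)=\mathrm d^\nabla b+(\eta+\tau\eta'+\eps b)\wedge(\eta+\tau\eta'+\eps b).
\]
We take $b$ in the Sobolev space $H^4$. Then $\Phi$ is a smooth map into the $2$-forms of class $H^3$, and $\Phi(0,0,b_0)=0$. Its derivative in $(\tau,b)$ at this point is
\[
(\dot\tau,\dot b)\mapsto\mathrm d^\nabla\dot b+\dot\tau(\eta\wedge\eta'+\eta'\wedge\eta).
\]
By Hodge theory the first term covers all exact forms. By \eqref{eq:wedge} the second spans the one-dimensional cokernel. The derivative is therefore onto. The implicit function theorem in Hilbert spaces gives a smooth path of zeros $(\eps,\tau(\eps),b(\eps))$ through $(0,0,b_0)$. We put $\tau_1=\tau'(0)$ and use the embedding $H^4\subseteq C^2$.
\end{proof}

Let $\pi_\eps\colon\Lambda\to\SL_3(\R)$ be the holonomy of $\nabla^\eps$ at the base point $i$. The representation $\pi_0$ is Borel Anosov, and this is an open condition \cite{Lab06,GW12,BPS19}. So $\pi_\eps$ is Borel Anosov for small $\eps$. It then has finite kernel, and it is faithful because $\Lambda$ is torsion-free.

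\subsection{Average length}
Write $\nabla^\eps$ as the sum of a metric connection and a symmetric part $\Psi^\eps$. For a unit tangent vector $\xi$, let $h_\eps(\xi)\ge0$ be the difference between the largest and the smallest eigenvalue of $\Psi^\eps(\xi)$.

\begin{lemma}\label{la:mean}
For small $\eps\neq0$, the mean of $h_\eps$ with respect to the Liouville probability measure on $T^1S$ is less than $1$.
\end{lemma}

\begin{proof}
Let $b$ be the $\operatorname{End}(V)$ block of $b_0$. The endomorphism $\Psi^0(\xi)=\diag(\Psi(\xi),0)$ has the simple eigenvalues $\frac12,0,-\frac12$. The difference of the two extreme spectral projections is $2\Psi^0(\xi)$. Now $\eta$ is skew-symmetric and $\eta'$ is block off-diagonal. First order perturbation theory in $\eps^2$ therefore gives
\[
h_\eps(\xi)=1+2\eps^2\tr\big(\Psi(\xi)b(\xi)\big)+O(\eps^3).
\]
The mean of $2\tr(\Psi(\xi)b(\xi))$ over a unit tangent circle is
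\[
B\coloneqq\tr\big(\Psi(\xi_1)b(\xi_1)\big)+\tr\big(\Psi(\xi_2)b(\xi_2)\big).
\]
By \eqref{eq:wedge} we have $\mathrm d^\nabla b(\xi_1,\xi_2)=-|w|^2J$. Together with \eqref{eq:dJ} this yields
\[
\big(\mathrm d\tr(Jb)\big)(\xi_1,\xi_2)=2B+2|w|^2 .
\]
Stokes' theorem gives $\int_SB=-\int_S|w|^2<0$, and the lemma follows.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:surface}}
\emph{The critical exponent.}
Fix a small $\eps\ne0$. Let $\kappa<1$ be the mean of $h_\eps$, and let $\kappa<\kappa'<1$. Consider a $\nabla^\eps$-parallel section along a unit speed curve with velocity $\xi$. The logarithmic derivative of its norm lies between the extreme eigenvalues of $-\Psi^\eps(\xi)$. Hence parallel transport $\mathcal T$ along the curve satisfies $\log(\|\mathcal T\|\|\mathcal T^{-1}\|)\le\int h_\eps$.

Let $\mathcal F\subseteq X$ be a bounded Borel fundamental domain for $\Lambda$, and let $\phi_s$ be the geodesic flow. For $T>0$ and a unit vector $\xi$ based in $\mathcal F$, let $\lambda(\xi)\in\Lambda$ be the element such that $\phi_T\xi$ is based in $\lambda(\xi)\mathcal F$. Close up the geodesic segment in $S$ by paths of bounded length. By \eqref{eq:rho} we get
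\[
\rho\big(\mu_+(\pi_\eps(\lambda(\xi)))\big)\le\int_0^Th_\eps(\phi_s\xi)\,\mathrm ds+C,
\]
with $C$ independent of $T$ and $\xi$.

The Liouville measure is flow invariant. By Markov's inequality, the integral is at most $\kappa'T$ on a set of $\xi$ of measure at least $1-\kappa/\kappa'$. On the other hand, the map $\xi\mapsto\lambda(\xi)$ takes any given value on a set of measure $O(e^{-T})$. Indeed, a circle of radius $T$ has length $2\pi\sinh T$ and meets a translate of $\mathcal F$ in a set of bounded length. So at least $ce^T$ elements $\lambda\in\Lambda$ satisfy $\rho(\mu_+(\pi_\eps(\lambda)))\le\kappa'T+C$. Therefore $\delta_\rho(\pi_\eps(\Lambda))\ge1/\kappa'>1$.

\emph{Zariski density.}
Suppose that $\pi_\eps(\Lambda)$ is not Zariski dense. It is not virtually solvable, so it preserves a non-degenerate quadratic form, a line, or a plane.

In the first case it is conjugate to a discrete subgroup of $\mathrm{SO}(2,1)$. There $\rho\circ\mu_+$ is twice the hyperbolic displacement, up to a bounded error. This gives $\delta_\rho\le1/2$.

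In the other two cases, if $\eps$ is small, the invariant subspace is close to $\R e_3$ or to $\R e_1+\R e_2$, the only non-trivial invariant subspaces of $\pi_0$. The action $\beta$ on the two-dimensional quotient or subspace is then close to the inclusion of $\Lambda$. So its projectivization is a discrete faithful representation into $\mathrm{PSL}_2(\R)$. We have
\[
\|\pi_\eps(\lambda)\|\,\|\pi_\eps(\lambda)^{-1}\|\ge c\,\|\beta(\lambda)\|\,\|\beta(\lambda)^{-1}\|=c\,e^{\dist(i,\beta(\lambda)i)},
\]
which gives $\delta_\rho\le1$. Both conclusions contradict the first part of the proof. \qed

\subsection{Limit sets}
\begin{corollary}\label{cor:dim}
The subgroups of $\SL_3(\R)$ in Theorems~\ref{thm:dense} and~\ref{thm:surface} have limit sets in $\mathbb P(\R^3)$ of Hausdorff dimension greater than $3/2$.
\end{corollary}

\begin{proof}
Let $\alpha_1(v)=v_1-v_2$ and $\alpha_2(v)=v_2-v_3$, so that $\rho=\alpha_1+\alpha_2$. Li, Pan, and Xu \cite[\S1.1]{LPX} proved that the dimension of the limit set of an irreducible Anosov subgroup $\Gamma$ equals its affinity exponent. In particular, the dimension is at least $s\in(1,2]$ whenever
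\[
\sum_{\gamma\in\Gamma}e^{-(\alpha_1+(s-1)\rho)(\mu_+(\gamma))}=\infty .
\]
Inversion in $\Gamma$ exchanges $\alpha_1$ and $\alpha_2$, and $e^{-\alpha_1}+e^{-\alpha_2}\ge2e^{-\rho/2}$. So this series is at least $\sum_\gamma e^{-(s-1/2)\rho(\mu_+(\gamma))}$. Since $\delta_\rho(\Gamma)>1$, it diverges for some $s>3/2$.
\end{proof}

\end{document}
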